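\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,a4wide}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\data}{\mathtt{data}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\en}[1]{\|#1\|_{\E}}

\title[Stability of the nonlinear nonlocal Harnack inequality]{Stability of the Harnack inequality for nonlinear nonlocal equations with degenerate kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R11; 47G20; 35B65; 31C45}
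\keywords{Nonlinear nonlocal operator; mixed order; degenerate kernel; Harnack inequality; stability}

\begin{document}

\begin{abstract}
We consider integro-differential equations of $p$-Laplace type, $1<p<\infty$, whose symmetric kernel may degenerate and may change its order from point to point. We prove that the scale-invariant Harnack inequality is stable: if it holds for one kernel, then it holds for every comparable measurable kernel, and even in the stronger form with a tail of the negative part. No scaling condition, doubling condition or pointwise bound is imposed on the kernel. For mixed-order equations with merely measurable coefficients, this reduces the Harnack inequality to the model equation and shows that it forces solutions to be continuous.
\end{abstract}

\maketitle

\section{Introduction}

We study the Harnack inequality for nonlinear nonlocal equations that have no prescribed order of differentiability. Let $\Omega\subset\R^n$, $n\ge2$, be a bounded open set and let $1<p<\infty$. The equations in question are
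\begin{equation}\label{eq}
\mathcal L_Ku(x)\coloneqq\mathrm{P.V.}\int_{\R^n}|u(x)-u(y)|^{p-2}(u(x)-u(y))K(x,y)\,dy=0,
\end{equation}
posed in subsets of $\Omega$, where $K\ge0$ is measurable and symmetric. They are the Euler--Lagrange equations of the energy
\[
\E(u)\coloneqq\iint_{\R^n\times\R^n}|u(x)-u(y)|^pK(x,y)\,dx\,dy.
\]
The guiding example is the mixed-order kernel of Lee, Ok and Song \cite{LOS},
\begin{equation}\label{mixed}
K=a(x,y)K_{sp}(x,y)+b(x,y)K_{tp}(x,y),\qquad 0<s<t<1.
\end{equation}
Here all four functions are measurable, symmetric and nonnegative. For some $0<\nu\le L$, each of the quantities $a+b$, $|x-y|^{n+sp}K_{sp}$ and $|x-y|^{n+tp}K_{tp}$ lies between $\nu$ and $L$. Either coefficient may vanish.

For kernels comparable to $|x-y|^{-n-sp}$, the Harnack inequality is due to Di Castro, Kuusi and Palatucci \cite{DKP14}; see also \cite{Coz,DKP16}. It contains a tail of the negative part of the solution, as proposed by Kassmann \cite{Kas}. Orlicz growth was treated in \cite{ChKW}. For \eqref{mixed}, it was proved in \cite{LOS} when $a\equiv1$ and $b\in C^{0,\alpha}$ with $\alpha\ge(t-s)p$. Estimates for double phase problems which retain a tail of the positive part are given in \cite{FZ}. Each of these results starts from explicit bounds on the kernel. Some hypothesis is needed, since the inequality can fail even for translation invariant linear operators \cite{BS,MM}. Deciding when it holds is delicate already for radial kernels \cite{Mal}.

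The principle behind Moser's theorem \cite{Mos} suggests a question that makes sense for every kernel: \emph{does the validity of the Harnack inequality depend only on the size of $K$?} For linear local operators and graphs this is the stability problem for the elliptic Harnack inequality. It was solved by Barlow and Murugan \cite{BM}, after work of Bass \cite{Bass}; see \cite{Yang} for related work on $p$-energies. For linear nonlocal operators, Chen, Kumagai and Wang \cite{CKW} proved stability under further assumptions. These include doubling and power-type scaling of capacities, and two-sided pointwise bounds on the kernel. They point out that the reduction in \cite{BM} relies on locality, and that the nonlocal Harnack inequality is not known to imply H\"older continuity.

In this paper we answer the question affirmatively for all $1<p<\infty$, with no quantitative assumption on $K$ other than the Harnack inequality itself. The point of the result is the nonlinear case $p\ne2$, in which we know of no earlier stability theorem for nonlocal equations.

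\subsection{Assumptions and main results}

We assume that
\begin{gather}
\int_\Omega\int_{\R^n}\min\{1,|x-y|^p\}K(x,y)\,dy\,dx<\infty,\label{K1}\\
\int_{\R^n}K(x,y)\,dy=\infty\quad\text{and}\quad\int_{\R^n\setminus\Omega}K(x,y)\,dy>0\qquad\text{for a.e. }x\in\Omega.\label{K2}
\end{gather}
These conditions are qualitative, and no constant below depends on them. They hold for every kernel of the form \eqref{mixed}. Weak solutions are defined in Section~\ref{prelim}. We say that $K$ satisfies the \emph{Harnack inequality} if there is $C_H\ge2$ such that
\begin{equation}\label{H}\tag{H}
\sup_{B_r}h\le C_H\inf_{B_r}h
\end{equation}
whenever $B_{2r}\subset\Omega$ and $h$ is a bounded weak solution of $\mathcal L_Kh=0$ in $B_{2r}$ with $h\ge0$ in $\R^n$. We consider all measurable symmetric kernels $K'$ with
\begin{equation}\label{comp}
\Lambda^{-1}K\le K'\le\Lambda K.
\end{equation}

For an open set $D\subset\Omega$, let $\F(D)$ be the space of measurable $\varphi$ with $\varphi=0$ outside $D$ and $\E(\varphi)<\infty$. The \emph{tail} of a function $g\ge0$ is defined by
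\[
T(g;D)^{p-1}\coloneqq\sup_{0\ne\varphi\in\F(D)}\frac1{\E(\varphi)}\int_D\int_{D^c}|\varphi(x)|^pg(y)^{p-1}K(x,y)\,dy\,dx.
\]
Under \eqref{comp} it changes by at most a constant factor, and
\begin{equation}\label{tailbound}
T(g;D)^{p-1}\le\sup_{x\in D}\frac{\int_{D^c}g(y)^{p-1}K(x,y)\,dy}{\int_{D^c}K(x,y)\,dy}.
\end{equation}
Thus, if $g$ vanishes in $B_{2r}$ and $K=|x-y|^{-n-sp}$, then $T(g;B_r)$ is bounded by a multiple of the usual tail of \cite{DKP14}.

\begin{theorem}[Stability of the Harnack inequality]\label{main}
Let $K$ satisfy \eqref{K1}, \eqref{K2} and \eqref{H}, and let $K'$ satisfy \eqref{comp}. If $u$ is a weak solution of $\mathcal L_{K'}u=0$ in a ball $B_{2r}\subset\Omega$ and $u\ge0$ in $B_{2r}$, then
\begin{equation}\label{harnack}
\sup_{B_r}u\le c\inf_{B_r}u+c\,T(u_-;B_{2r})
\end{equation}
with $c\equiv c(n,p,\Lambda,C_H)$. In particular, $K$ satisfies the Harnack inequality if and only if $K'$ does.
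\end{theorem}

\begin{corollary}[Mixed-order equations]\label{cor}
Let $K$ be given by \eqref{mixed}, with merely measurable $a$ and $b$.
\begin{enumerate}
\item The validity of \eqref{H} does not depend on the choice of $K_{sp}$ and $K_{tp}$. It depends only on the restriction of $b$ to $\{|x-y|\le1\}$ and that of $a$ to $\{|x-y|>1\}$, each up to bounded factors.
\item If \eqref{H} holds, then every bounded weak solution $u$ in a ball $B_R\subset\Omega$ with $R\le1/4$ satisfies
\[
\osc_{B_r}u\le c\Big(\frac{\log R}{\log r}\Big)^{\alpha}\|u\|_{L^\infty(\R^n)},\qquad 0<r\le R,
\]
where $c,\alpha>0$ depend only on $n,p,s,t,\nu,L,C_H$.
\end{enumerate}
\end{corollary}

\begin{remark}
The theorem has content even for $K'=K$: the inequality for globally nonnegative solutions implies the one with a tail. It also covers nonlinearities $A(x,y,\tau)=-A(y,x,-\tau)$ for which $\tau A(x,y,\tau)$ is comparable to $|\tau|^pK(x,y)$. Indeed, each solution of such an equation solves \eqref{eq} for some kernel satisfying \eqref{comp}. We do not treat $n=1$, since the proof uses the connectedness of annuli.
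\end{remark}

For $p\ne2$ the contributions of different parts of the exterior data cannot be added, and \eqref{H} says nothing about the difference of two solutions. Moreover, we have neither a Sobolev inequality, nor doubling of capacities, nor any rate of decay of tails. The proof handles this in three ways.
\begin{itemize}
\item[(i)] We replace supersolutions by \emph{weights}, that is, functions satisfying a logarithmic estimate like the one in \cite{DKP16}. Unlike supersolutions, weights can be added. They give a gain in energy under truncation (Lemma~\ref{gain}), which takes the place of the Sobolev inequality. The underlying computations are related to the ground state inequality of \cite{FS}.
\item[(ii)] Where capacities fail to double, \eqref{H} forces long jumps to carry almost all the energy of some cutoff function. This yields a mean value inequality (Lemma~\ref{mv}). The cutoff lives on a largest doubling ball, a device borrowed from non-doubling harmonic analysis \cite{Tol}.
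\item[(iii)] We pass through the scales by raising levels, in the spirit of Kilpel\"ainen and Mal\'y \cite{KM}, but along radii selected by the tails. Over a range of scales where the tail does not decay, the exterior data act as a source, and a quantitative strong maximum principle holds uniformly over the range (Lemma~\ref{round}).
\end{itemize}

Section~\ref{prelim} fixes the notation. Section~\ref{energy} contains the estimates that do not use \eqref{H}, and Section~\ref{onescale} derives the consequences of \eqref{H} at a single scale. Sections~\ref{upper} and \ref{lower} prove pointwise upper and lower bounds. These are combined in Section~\ref{final}.

\section{Preliminaries}\label{prelim}

\subsection{Notation and function spaces}

We put $\data=(n,p,\Lambda,C_H)$. The letter $c$ denotes a positive constant depending only on $\data$, unless stated otherwise. Suprema and infima of functions are essential, and inequalities between functions hold almost everywhere. For a ball $B$, the concentric dilate is $\lambda B$. All sets called $D$ are open subsets of $\Omega$. The letter $t$ is free for other uses until the proof of Corollary~\ref{cor}. We write
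\[
\nabla u=u(x)-u(y),\quad d\mu=K\,dx\,dy,\quad\Phi(\tau)=|\tau|^{p-2}\tau,\quad V_D(x)=\int_{D^c}K(x,y)\,dy,
\]
and $\E(u,\varphi)=\iint\Phi(\nabla u)\nabla\varphi\,d\mu$. Since
\begin{equation}\label{kill}
\E(\varphi)\ge2\int_D|\varphi|^pV_D\,dx\qquad\text{for }\varphi\in\F(D),
\end{equation}
condition \eqref{K2} makes $\F(D)$ a uniformly convex Banach space with norm $\en\varphi=\E(\varphi)^{1/p}$.

A measurable $u:\R^n\to\R$ with $\iint_{D\times\R^n}|\nabla u|^p\,d\mu<\infty$ is a \emph{weak solution} of $\mathcal L_{K'}u=0$ in $D$ if $\iint\Phi(\nabla u)\nabla\varphi\,K'\,dx\,dy=0$ for all $\varphi\in\F(D)$. It is a weak supersolution if the integral is nonnegative for $\varphi\ge0$. Let $\A(D)$ be the set of bounded $u$ for which this energy is finite. By \eqref{K1}, $\A(D)$ contains the bounded Lipschitz functions, and also the bounded functions that vanish near $\overline D$.

Until the last step of the proof of Theorem~\ref{main}, all functions are bounded. A \emph{solution} is an element of $\A(D)$ that is a weak solution for some $K'$ satisfying \eqref{comp}. We say \emph{$K$-solution} or \emph{$K$-supersolution} when the kernel is $K$ itself. If $u$ is a solution, so is $\lambda u+a$ for $\lambda,a\in\R$.

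For $g\in\A(D)$ and a measurable $E\subset D$, let $\mathcal R^D_Eg$ minimize the energy over $(D\times\R^n)\cup(\R^n\times D)$ among all $v\in g+\F(D)$ with $v\ge g$ in $E$. It exists, is unique, and by truncation lies between $\inf g$ and $\sup g$. It is a $K$-supersolution in $D$, and $\E(\mathcal R^D_Eg,\varphi)=0$ whenever $\varphi\in\F(D)$ vanishes in $E$. Testing with $(\mathcal R^D_Eg-v)_+$ shows that $\mathcal R^D_Eg\le v$ for every $K$-supersolution $v$ in $D$ with $v\ge g$ in $E\cup D^c$. We use two special cases:
\begin{itemize}
\item $H_Dg=\mathcal R^D_\emptyset g$ is the $K$-solution in $D$ with exterior data $g$.
\item For bounded $0\le w\in\F(D)$, the function $\overline w=\mathcal R^D_Dw\in\F(D)$ is a $K$-supersolution in $D$ with $\overline w\ge w$ and $\E(\overline w)\le\E(w)$.
\end{itemize}

For $E\Subset D$ let $\capa(E,D)=\min\{\E(\varphi):\varphi\in\F(D),\ \varphi\ge1\text{ in }E\}$. This is subadditive in $E$. The minimizer $e_E$, the \emph{potential} of $E$ in $D$, takes values in $[0,1]$. It is a $K$-supersolution in $D$ and a $K$-solution in $D\setminus\overline E$. For $0\le\theta\le1$, the function $\min\{e_E,\theta\}-\theta e_E$ vanishes in $E$, and therefore
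\begin{equation}\label{flux}
\E(\min\{e_E,\theta\})\le\E(e_E,\min\{e_E,\theta\})=\theta\capa(E,D).
\end{equation}

The tail is monotone and homogeneous in $g$, and
\[
T(1;D)\le1,\qquad T(g_1+g_2;D)\le cT(g_1;D)+cT(g_2;D).
\]
If $g=0$ in $D$ and $D_1\subset D$, then $T(g;D_1)\le T(g;D)$.

Given concentric balls $B\Subset B'\subset\Omega$, let $\widehat B$ be the concentric ball whose radius is the geometric mean of their radii. The \emph{size} of $g\ge0$ is
\[
S(g;B,B')=\capa(\widehat B,B')^{-1/p}\min\{\en w:\ w\in\F(B'),\ w\ge g\text{ in }B\}.
\]
The minimizer can be taken bounded and nonnegative. The size is monotone, homogeneous and subadditive, and $S(1;B,B')\le1$. Finally we put
\[
S(g;B)=S(g;B,4B),\qquad N(g;B)=S(g;B)+T(g\one_{B^c};\tfrac12B).
\]

\subsection{Technical results}

Chains of balls give an exponent $\kappa\equiv\kappa(\data)$ with the following two properties. If $h\ge0$ is a $K$-solution in a ball $Q$, then
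\begin{equation}\label{chain1}
\sup_{\lambda Q}h\le c(1-\lambda)^{-\kappa}\inf_{\lambda Q}h,\qquad\tfrac12\le\lambda<1.
\end{equation}
If $B_{2d}(z)\subset\widehat B$, $0<d'\le d$, and $h\ge0$ is a $K$-solution in $B'\setminus\overline{B_{d'/2}(z)}$, then
\begin{equation}\label{chain2}
\sup_{\widehat B\setminus B_{d'}(z)}h\le c(d/d')^\kappa\inf_{\widehat B\setminus B_d(z)}h.
\end{equation}
In \eqref{chain2} we use $n\ge2$, and $c$ also depends on the ratios between $d$ and the radii of $B$ and $B'$.

\begin{lemma}\label{enlem}
Let $D\Subset D'$, $0\le g\in\A(D)$ and $v=H_Dg-g$. Then $\E(v)\le c\iint_{D\times\R^n}|\nabla g|^p\,d\mu$, and
\[
\E(v)\le c\iint_{D\times D'}|\nabla g|^p\,d\mu+c\Big(\sup_Dg+T(g;D')\Big)^p\capa(D,D').
\]
\end{lemma}

\begin{proof}
We have $\E(g+v,v)=0$ and $\Phi(\xi+\eta)\xi\ge c^{-1}|\xi|^p-c|\eta|^{p-1}|\xi|$. Hence
\[
\E(v)\le c\iint_{D\times\R^n}|\nabla g|^{p-1}|\nabla v|\,d\mu,
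\]
and H\"older's inequality gives the first claim. For the second, use H\"older's inequality on $D\times D'$ only. Put $t=\sup_Dg+T(g;D')$ and $q(x)=\int_{(D')^c}(\sup_Dg+g(y))^{p-1}K\,dy$. Then $\int|\varphi|^pq\le ct^{p-1}\E(\varphi)$ for $\varphi\in\F(D')$. So the remaining part is at most
\[
c\int_D|v|q\le c\Big(\int|v|^pq\Big)^{1/p}\Big(\int_Dq\Big)^{1-1/p}\le ct^{p-1}\en v\capa(D,D')^{1-1/p}.\qedhere
\]
\end{proof}

\begin{lemma}[{\cite[Lemma 6.1]{Giu}}]\label{iter}
Let $Y\ge0$ be bounded on $[\lambda_0,\lambda_1]$, and let $A,\kappa>0$. If $Y(\lambda')\le\frac12Y(\lambda)+A(\lambda-\lambda')^{-\kappa}$ whenever $\lambda_0\le\lambda'<\lambda\le\lambda_1$, then $Y(\lambda_0)\le c(\kappa)A(\lambda_1-\lambda_0)^{-\kappa}$.
\end{lemma}

\section{Caccioppoli and logarithmic estimates}\label{energy}

In pointwise computations, the indices $1$ and $2$ denote values at $x$ and $y$. For $f\ge0$ put
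\[
\pi_f=\max\{f_1,f_2\}^{p-1}\min\{f_1,f_2\},\qquad\E^f(\zeta)=\iint\pi_f|\nabla\zeta|^p\,d\mu.
\]
Note that $\pi_f$ is monotone in $f$.

\begin{lemma}\label{cacc}
Let $u$ be a solution in $D$ and $f=u_+$. Then $\E(f\zeta)\le c\,\E^f(\zeta)$ for every bounded $0\le\zeta\in\F(D)$.
\end{lemma}

\begin{proof}
Test the equation with $f\zeta^p$. By symmetry let $u_1\ge u_2$. If $f_2=0$, then $\Phi(\nabla u)\nabla(f\zeta^p)\ge|\nabla(f\zeta)|^p$. If $f_2>0$, then $\nabla u=\nabla f\ge0$. Using $|\zeta_1^p-\zeta_2^p|\le c\zeta_1^{p-1}|\nabla\zeta|+c|\nabla\zeta|^p$ and Young's inequality, we get
\[
\Phi(\nabla u)\nabla(f\zeta^p)=(\nabla f)^p\zeta_1^p+(\nabla f)^{p-1}f_2(\zeta_1^p-\zeta_2^p)\ge\tfrac12(\nabla f)^p\zeta_1^p-c\,\pi_f|\nabla\zeta|^p.
\]
Since $\nabla(f\zeta)=\zeta_1\nabla f+f_2\nabla\zeta$, in both cases $\Phi(\nabla u)\nabla(f\zeta^p)\ge c^{-1}|\nabla(f\zeta)|^p-c\,\pi_f|\nabla\zeta|^p$. Integrate against $K'$ and use \eqref{comp}.
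\end{proof}

Let $\Theta(\tau)=(\tau-1)_+^p/\tau$. This function is nondecreasing. It satisfies $\Theta(\tau)\ge c^{-1}(\log\tau)^p$ for $\tau\ge1$, and $\Theta(\tau)\ge2^{-p}\tau^{p-1}$ for $\tau\ge2$. A bounded measurable function $\omega$ with $\inf\omega>0$ is a \emph{weight in $D$} with constant $A$ if
\begin{equation}\label{weight}
\iint|\varphi(x)|^p\,\Theta\Big(\frac{\omega(y)}{\omega(x)}\Big)\,d\mu\le A\,\E(\varphi)\qquad\text{for all }\varphi\in\F(D).
\end{equation}
It is then a weight in every open subset of $D$.

\begin{lemma}\label{weights}
\begin{enumerate}
\item A positive multiple of a weight is a weight with the same constant. A sum of weights is a weight, and the constants add.
\item If $F\ge0$ vanishes in $D$ and $T(F;D)\le t$ with $t>0$, then $t+F$ is a weight in $D$ with constant $1$. Conversely, every weight satisfies $T(\omega;D)\le c(A)\sup_D\omega$.
\item Let $u$ be a solution or a $K$-supersolution in $D$. If $\omega$ is a weight in $D$ with constant $A$ and $u\ge-\omega$ in $\R^n$, then $u+2\omega$ is a weight in $D$ with constant $c(1+A)$.
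\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use $(\omega_2+\omega_2')/(\omega_1+\omega_1')\le\max\{\omega_2/\omega_1,\omega_2'/\omega_1'\}$. For (2), use $\Theta(1+\tau)\le\tau^{p-1}$ and $\tau^{p-1}\le2^{p-1}+2^p\Theta(\tau)$, together with \eqref{kill}.

For (3), let $U=u+2\omega\ge\omega$. By truncation we may assume that $\varphi\ge0$ is bounded. Then $\psi=\varphi^pU^{1-p}$ belongs to $\F(D)$, because \eqref{weight} gives $\iint\min\{\varphi_1,\varphi_2\}^p|\nabla\omega|^p\,d\mu<\infty$. We claim that, when $U_1\le U_2$,
\begin{equation}\label{ptw}
\Phi(\nabla u)\nabla\psi\le-c^{-1}\varphi_1^p\Theta\Big(\frac{U_2}{U_1}\Big)+c|\nabla\varphi|^p+c\varphi_1^p\Theta\Big(\frac{\omega_2}{\omega_1}\Big)+c\varphi_2^p\Theta\Big(\frac{\omega_1}{\omega_2}\Big).
\end{equation}
Testing the equation with $\psi$ then proves (3).

By homogeneity let $U_1=1$ and $U_2=\tau\ge1$. Put $d=u_2-u_1$ and $e=2|\nabla\omega|$. Then $|d-(\tau-1)|\le e\le2\tau$, and
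\[
\Phi(\nabla u)\nabla\psi=-\Phi(d)\varphi_1^p(1-\tau^{1-p})-\Phi(d)\tau^{1-p}(\varphi_1^p-\varphi_2^p).
\]
Here $1-\tau^{1-p}$ is comparable to $(\tau-1)/\tau$. Since $|d|\le3\tau$, the last term is at most $\eps\varphi_1^p|d|^p/\tau+c_\eps|\nabla\varphi|^p$ in modulus, for any $\eps>0$.

If $e\le(\tau-1)/2$, then $d$ is comparable to $\tau-1$, and \eqref{ptw} follows by taking $\eps$ small. Otherwise $|d|\le3e$ and $\tau-1\le2e$, so it suffices to bound $\varphi_1^pe^p/\tau$ by the last three terms of \eqref{ptw}. If $\omega_2\ge\omega_1$, then $e^p/\tau\le2^p\Theta(\omega_2/\omega_1)$, since $\omega\le U$. If $\omega_2<\omega_1$, then $e^p\le2^p(1-\omega_2/\omega_1)^p\le2^p\min\{1,\Theta(\omega_1/\omega_2)\}$, and we use $\varphi_1^p\le c\varphi_2^p+c|\nabla\varphi|^p$.
\end{proof}

Every weight below arises from a bounded number of these operations. Its constant therefore depends only on $p$ and $\Lambda$, and we do not mention it again.

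If $h\ge0$ is a $K$-supersolution in $D$, then $h+\eps$ is a weight for every $\eps>0$. This has two consequences. First,
\begin{equation}\label{tailsup}
T(h;D)\le c\sup_Dh.
\end{equation}
Second, if $h\ge1$ in $E$ and $h\le\theta$ in $E'$, where $0<\theta\le1/4$, then
\begin{equation}\label{jump}
\iint_{E'\times E}|\varphi(x)|^p\,d\mu\le c\,\theta^{p-1}\E(\varphi)\qquad\text{for all }\varphi\in\F(D).
\end{equation}

\begin{lemma}\label{gain}
There is $\gamma\equiv\gamma(p,\Lambda)>0$ with the following property. Let $u$ be a solution in $D$, $\omega$ a weight in $D$, and $0\le w\in\F(D)$. If $u_+\le\max\{\omega,w\}$ in $\R^n$, then for every $k\ge1$ there is $0\le w'\in\F(D)$ with
\[
u_+\le\max\{k\omega,w'\}\quad\text{in }\R^n,\qquad\en{w'}\le2k^{-\gamma}\en w.
\]
\end{lemma}

\begin{proof}
If $\tau=\omega_2/\omega_1\ge1$, then
\[
\pi_\omega|\nabla(w/\omega)|^p=\tau^{-1}|(\tau-1)w_1+\nabla w|^p\le cw_1^p\Theta(\tau)+c|\nabla w|^p.
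\]
Hence $v=\max\{1,w/\omega\}$ satisfies $\E^\omega(v)\le c\,\E(w)$.

For $k_0>1$ put $\zeta=\min\{1,\log v/\log k_0\}\in\F(D)$, and let $f=u_+$. Since $f\le\omega v$, we have $\pi_f\le\pi_\omega\max\{v_1^{p-1}v_2,v_1v_2^{p-1}\}$. Moreover,
\[
\max\{v_1^{p-1}v_2,v_1v_2^{p-1}\}\,|\nabla\log v|^p\le c|\nabla v|^p,
\]
because $\max\{1,p-1\}<p$. Lemma~\ref{cacc} now gives $\E(f\zeta)\le c(\log k_0)^{-p}\E(w)$. Fix $k_0$ so that $\en{f\zeta}\le\frac12\en w$.

Where $f>k_0\omega$ we have $w\ge f$ and $\zeta=1$. Thus $f\le\max\{k_0\omega,f\zeta\}$. Since $k_0\omega$ is a weight with the same constant, we can repeat this step $\lfloor\log k/\log k_0\rfloor$ times. The claim follows with $\gamma=\log2/\log k_0$.
\end{proof}

\section{Estimates at a single scale}\label{onescale}

From now on \eqref{H} is in force. The first lemma is a capacitary relative of the condition UJS of \cite{BBK}.

\begin{lemma}\label{ujs}
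Let $4Q\subset\Omega$ be a ball, and let $E\subset\Omega$ be measurable and at positive distance from $4Q$. Then, for $g\ge0$,
\[
\iint_{E\times Q}g(y)^{p-1}\,d\mu\le c\,S(g;Q)^{p-1}\mu(E\times4Q).
\]
\end{lemma}

\begin{proof}
Put $m=\capa(2Q,4Q)$ and $\eta=\mu(E\times4Q)<\infty$. Both sides are additive in $E$. After cutting $E$ into small pieces, we may therefore assume that $0<\theta\coloneqq C_H(4\eta/m)^{1/(p-1)}\le1/4$.

Let $h=H_{4Q}\one_E$ and $t=\inf_{2Q}h$. Testing with $\varphi=\min\{h,t\}\one_{4Q}$ gives $t^pm\le\E(\varphi)\le4t\eta$. By \eqref{H}, $h\le\theta$ in $2Q$. Let $w$ realize $S(g;Q)$. Then \eqref{jump} and the symmetry of $\mu$ give
\[
\iint_{E\times Q}g(y)^p\,d\mu\le c\,\theta^{p-1}\E(w)\le c\,S(g;Q)^p\eta.
\]
Conclude by H\"older's inequality.
\end{proof}

The following mean value inequality is immediate when $\frac12Q$ carries a fixed fraction of the capacity of $\widehat B$. Its content lies in the opposite case.

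\begin{lemma}\label{mv}
Let $Q\subset B\Subset B'\subset\Omega$ be balls, with $B$ and $B'$ concentric. Let $u$ be a solution in $Q$ and $f=u_+$. If $t/A\le f\le t$ in $\frac12Q$, then
\[
t\le c\big[S(f;B,B')+T(f\one_{B^c};\tfrac12Q)\big].
\]
Here $c$ depends only on $\data$, $A$ and the ratios of the radii. In particular, this applies with $t=\sup_{\frac12Q}f$ and $A=C_H$ when $f\ge0$ is a $K$-solution in $Q$.
\end{lemma}

\begin{proof}
In this proof, capacities and potentials are taken in $B'$, and constants may depend on $A$ and on the ratios of the radii. Let $M$ be the quantity in brackets and $m_*=\capa(\widehat B)$. Choose $0\le w\in\F(B')$ with $w\ge f$ in $B$ and $\E(w)\le M^pm_*$.

Let $z\in\frac18Q$ be a Lebesgue point of $V_\Omega$ with $V_\Omega(z)>0$. Let $P_i$ be the ball centered at $z$ whose radius is $4^{-i-1}$ times that of $Q$, and put $m_i=\capa(P_i)$. Then $P_0\subset\frac12Q$, and $\liminf4^{ni}m_i>0$ by \eqref{kill}.

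Let $\delta\in(0,1/2)$ be fixed later. If $m_0\ge\delta m_*$, then $(t/A)^pm_0\le\E(w)$, and we are done. So assume $m_0<\delta m_*$.

\emph{Step 1: A doubling ball.} Put $\kappa_1=\kappa(p-1)$ and $\kappa_2=\kappa_1+n+1$. There is a first $j\ge0$ with $m_{j+1}\ge4^{-\kappa_2}m_j$. Then
\begin{equation}\label{mi}
m_i\le4^{-\kappa_2i}\delta m_*\qquad\text{for }0\le i\le j.
\end{equation}
Let $P$ be either $P_{j+1}$ or $\frac12P_j$. Since $\capa(\widehat B\setminus P_0)\ge m_*/2$, \eqref{flux} shows that $(\inf_{\widehat B\setminus P_0}e_P)^{p-1}\le2m_j/m_*$. By \eqref{chain2} and \eqref{mi},
\begin{equation}\label{eP}
e_P^{p-1}\le c\,4^{\kappa_1i}m_j/m_*\le c\delta\eqqcolon\vartheta^{p-1}\qquad\text{in }\widehat B\setminus P_i,\quad0\le i\le j.
\end{equation}
For $P=P_{j+1}$, the bound with $i=j$ also holds in $\widehat B\setminus\frac12P_j$. We take $\delta$ so small that $\vartheta\le1/4$.

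\emph{Step 2: A cutoff function dominated by long jumps.} Let $\omega=e_{P_{j+1}}+\vartheta$, a weight in $B'$, and define
\[
\phi=\frac{\big(\log(\omega/2\vartheta)\big)_+}{\log((1+\vartheta)/2\vartheta)}\,\one_{P_j}.
\]
Then $0\le\phi\le1$, $\phi=1$ in $P_{j+1}$, and $\phi\in\F(\frac12P_j)$. Hence $m_j\le c\,m_{j+1}\le c\,\E(\phi)$. Taking $\varphi=e_{P_j}$ in \eqref{weight} gives
\[
\iint_{P_j\times P_j}|\nabla\phi|^p\,d\mu\le c|\log\vartheta|^{-p}m_j.
\]
By \eqref{jump} and \eqref{eP} for $P=\frac12P_j$, every $\varphi\in\F(B')$ satisfies
\begin{equation}\label{long}
\iint_{\frac12P_j\times(\widehat B\setminus P_i)}|\varphi(y)|^p\,d\mu\le c\,4^{\kappa_1i}\frac{m_j}{m_*}\E(\varphi),\qquad0\le i\le j.
\end{equation}
Take $\varphi=e_{P_{i-1}}$ for $1\le i\le j$, use \eqref{mi}, and sum over $i$. This gives $\mu(\frac12P_j\times(P_0\setminus P_j))\le c\delta m_j$. Consequently,
\[
I\coloneqq\iint_{P_0\times P_0}|\nabla\phi|^p\,d\mu\le\eps(\delta)\E(\phi),\qquad\text{where }\eps(\delta)\to0\text{ as }\delta\to0.
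\]
Put $J=\int\phi^pV_{P_0}$, so that $\E(\phi)=I+2J$. For small $\delta$ we have $J\ge\E(\phi)/4$.

\emph{Step 3: Conclusion.} Taking $i=0$ and $\varphi=w$ in \eqref{long} gives $\iint_{P_0\times(B\setminus P_0)}\phi(x)^pf(y)^p\,d\mu\le cM^p\E(\phi)$. By H\"older's inequality in $B\setminus P_0$, and by the definition of the tail outside $B$,
\[
\iint_{P_0\times P_0^c}\phi(x)^pf(y)^{p-1}\,d\mu\le cM^{p-1}\E(\phi).
\]
For $x\in P_0$ and $\eta\in(0,1)$ we have $\pi_f\le\eta t^p+c_\eta tf(y)^{p-1}$. Lemma~\ref{cacc} therefore yields
\[
2(t/A)^pJ\le\E(f\phi)\le c(\eps(\delta)+\eta)t^p\E(\phi)+c_\eta tM^{p-1}\E(\phi).
\]
Choosing $\delta$ and $\eta$ small gives $t\le cM$.
\end{proof}

\begin{lemma}\label{loc}
Let $4Q\Subset B\Subset B'\subset\Omega$ be balls, with $B$ and $B'$ concentric, and let $t>0$. Suppose that $0\le g\le w\one_B+F$, where $w\in\F(B')$ and $F$ are nonnegative and
\[
\E(w)\le t^p\capa(\widehat B,B'),\qquad F\le t\ \text{ in }4Q,\qquad T(F;4Q)\le t.
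\]
Let $u$ be a solution in $4Q$ and $k\ge1$. Then the following hold, with $c$ depending only on $\data$ and the ratios of the radii.
\begin{enumerate}
\item $T(g\one_{Q^c};\frac12Q)\le ct$.
\item If $u_+\le g$, then $N(u_+;Q)\le ct$ and $S((u-ckt)_+;Q)\le ck^{-\gamma}t$.
\item If $h\ge0$ is a $K$-solution in $4Q$ and $h\le u+g$, then
\[
N((h-ku)_+;Q)\le c\Big(kt+k^{-\gamma}\sup_{2Q}h\Big).
\]
\end{enumerate}
The hypothesis on $g$ holds, with $B'=4B$, whenever $4Q\subset\frac12B$ and $N(g;B)\le t$.
\end{lemma}

\begin{proof}
For the last assertion take $F=g\one_{B^c}$. Put $m=\capa(2Q,4Q)$ and let $e$ be the potential of $2Q$ in $4Q$.

For $1\le\lambda\le2$ let $v_\lambda=\mathcal R^{4Q}_{4Q\setminus\lambda Q}(w\one_B)$. This is a nonnegative $K$-supersolution in $4Q$ and a $K$-solution in $\lambda Q$. It vanishes outside $B$, and $v_\lambda\le\overline w$, where $\overline w$ is taken in $B'$. Hence $S(v_\lambda;B,B')\le t$, and Lemma~\ref{mv} gives $v_\lambda\le ct$ in $\frac12Q$. By Lemma~\ref{weights},
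\[
\omega_\lambda\coloneqq(t+F\one_{(4Q)^c})+(t+v_\lambda)
\]
is a weight in $4Q$. By construction and \eqref{chain1},
\begin{equation}\label{omlam}
g\le\omega_\lambda\ \text{ outside }\lambda Q,\qquad\omega_\lambda\le c(\lambda-\lambda')^{-\kappa}t\ \text{ in }\lambda'Q\quad(\tfrac12\le\lambda'<\lambda).
\end{equation}
Thus $T(g\one_{Q^c};\frac12Q)\le T(\omega_1;\frac12Q)\le ct$, which is (1).

(2) Let $Y(\lambda)=\min\{\en\varphi:0\le\varphi\in\F(4Q),\ \varphi\ge u_+\text{ in }\lambda Q\}$. This is bounded on $[1,2]$. If $\varphi$ realizes $Y(\lambda)$, then $u_+\le\max\{\omega_\lambda,\varphi\}$ in $\R^n$. Lemma~\ref{gain} and \eqref{omlam} give $0\le\varphi'\in\F(4Q)$ with
\begin{equation}\label{step}
u_+\le ck(\lambda-\lambda')^{-\kappa}t\,e+\varphi'\ \text{ in }\lambda'Q,\qquad\en{\varphi'}\le2k^{-\gamma}Y(\lambda).
\end{equation}
Taking first a fixed $k$ with $2k^{-\gamma}\le1/2$, we obtain from Lemma~\ref{iter} that
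\begin{equation}\label{Y}
Y(3/2)\le ct\,m^{1/p}.
\end{equation}
Together with (1), this bounds $N(u_+;Q)$. The second claim is \eqref{step} with $\lambda=3/2$ and $\lambda'=1$.

(3) We have $u_-\le g$. By \eqref{Y} for $-u$, there is $0\le\varphi\in\F(4Q)$ with $\varphi\ge u_-$ in $\frac32Q$ and $\en\varphi\le ct\,m^{1/p}$. Then $\omega=\omega_{3/2}+(t+\overline\varphi)$ is a weight in $4Q$, with $u\ge-\omega$ in $\R^n$ and $S(\omega;Q)\le ct$. Hence $U=u+2\omega$ is a weight in $4Q$.

Outside $\frac32Q$ we have $h\le u+g\le U$. So $h\le\max\{U,\theta e\}$ in $\R^n$, where $\theta=\sup_{2Q}h$. Lemma~\ref{gain}, applied to $h$, gives $h\le\max\{kU,w'\}$ with $\en{w'}\le2k^{-\gamma}\theta m^{1/p}$. Thus $(h-ku)_+\le2k\omega+w'$, which bounds the size. For the tail, use (1) and $(h-ku)_+\le kg$.
\end{proof}

We now fix a center $x$ and abbreviate
\[
B_\rho=B_\rho(x),\qquad g^R=g\one_{B_R^c},\qquad T_\rho(g)=T(g;B_\rho),\qquad N_\rho(g)=N(g;B_\rho).
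\]
In particular, $1^R$ is the indicator function of $B_R^c$. Let $\mathcal Q_\rho$ consist of $B_\rho$ and the balls $B_{\rho/16}(y)$ with $|y-x|=\rho$. Put $S_\rho(g)=\sup_{Q\in\mathcal Q_\rho}S(g;Q)$. All balls that occur are understood to lie in $\Omega$.

\begin{lemma}\label{rules}
There is $c_1\equiv c_1(\data)\ge1$ such that the following hold for $g\ge0$.
\begin{enumerate}
\item If $\rho\le R$, then $N_\rho(g)\le c_1\sup_{\rho\le\sigma\le R}S_\sigma(g)+c_1T_{\rho/2}(g^R)$.
\item Let $u$ be a solution in $B_{4R}$. If $8^{-6}R\le\rho\le R/8$, then $N_\rho(u_+)\le cN_R(u_+)$ and $T_{\rho/2}(g^\rho)\le cN_R(g)$. For every $\theta>0$ there is $\lambda\equiv\lambda(\data,\theta)\ge1$ such that
\[
N_R(u_+)\le t\quad\Longrightarrow\quad S_{R/8}((u-\lambda t)_+)\le\theta t.
\]
\item For all $\beta,\delta>0$ there is $\ell_1\equiv\ell_1(\data,\beta,\delta)>0$ with the following property. Let $u$ be a solution in $B_{32\rho}$. Let $0\le F\le u_+$ vanish in $B_{32\rho}$, with $T_{32\rho}(F)\le1$ and $T_\rho(F)\ge\beta$. Then
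\[
S_\rho((\ell-u)_+)\le\delta\ell+c_1N_{8\rho}(u_-)\qquad\text{for }0<\ell\le\ell_1.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cover $B_R\setminus B_\rho$ by finitely many balls $Q=B_{|y-x|/16}(y)$, with $\rho\le|y-x|\le R$, such that the balls $4Q$ have bounded overlap. These lie at positive distance from $B_{\rho/2}$. For $\varphi\in\F(B_{\rho/2})$, apply Lemma~\ref{ujs} to the superlevel sets of $|\varphi|^p$ and integrate over the levels. This gives
\[
\iint_{B_{\rho/2}\times Q}|\varphi(z)|^pg(y)^{p-1}\,d\mu\le c\,S(g;Q)^{p-1}\iint_{B_{\rho/2}\times4Q}|\varphi(z)|^p\,d\mu.
\]
Sum over $Q$ and use \eqref{kill}.

(2) This is contained in Lemma~\ref{loc}(1) and (2) with $B=B_R$.

(3) Put $B=B_{8\rho}$, $D=\frac12B$, $m=\capa(2B,4B)$ and $h=H_DF$. By Lemma~\ref{enlem}, $\E(h\one_D)\le cm$, so Lemma~\ref{mv} gives $h\le c$ in $B_{2\rho}$. Also $\beta\le T_\rho(h)\le c\sup_{B_\rho}h$ by \eqref{tailsup}. So \eqref{H} gives $h\ge\beta/c_0$ in $B_{2\rho}$, with $c_0\equiv c_0(\data)$.

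Let $t>N_{8\rho}(u_-)$ and let $w$ realize $S(u_-;B)$. Then $\omega=2t+u_-\one_{B^c}+\overline w$ is a weight in $D$ with $u\ge-\omega$. Thus $U=u+2\omega$ is a weight in $D$, and $U\ge u_+\ge F$. Hence $h\le\max\{U,h\one_D\}$. For $k_1\ge1$, Lemma~\ref{gain} gives
\[
(h-k_1u)_+\le2k_1\omega+w',\qquad w'\in\F(D),\quad\en{w'}\le ck_1^{-\gamma}m^{1/p}.
\]
Outside $B$ we have $(h-k_1u)_+\le k_1u_-$. Therefore $N((h-k_1u)_+;B)\le c(k_1t+k_1^{-\gamma})$.

For $Q\in\mathcal Q_\rho$ we have $4Q\subset D$ and $2Q\subset B_{2\rho}$. Lemma~\ref{loc}(3), applied to $k_1u$, gives
\[
S((h-kk_1u)_+;Q)\le c(kk_1t+kk_1^{-\gamma}+k^{-\gamma}).
\]
With $\ell=\beta/(c_0kk_1)$, it follows that
\[
S((\ell-u)_+;Q)\le ct+c\beta^{-1}(kk_1^{-\gamma}+k^{-\gamma})\ell.
\]
Fix $k$ large, and then let $k_1$ be any sufficiently large number. Finally let $t\downarrow N_{8\rho}(u_-)$.
\end{proof}

Let $u$ be a solution in $D$. We call $x\in D$ a \emph{good point} if $\int K(x,y)\,dy=\infty$ and $x$ is a Lebesgue point of each of the following functions:
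\begin{itemize}
\item $u$;
\item $z\mapsto\int|u(z)-u(y)|^pK(z,y)\,dy$;
\item $V_P$, for every ball $P\subset\Omega$ with rational center and radius that contains $x$.
\end{itemize}
Almost every point of $D$ is good.

\begin{lemma}\label{good}
Let $x$ be a good point. Then $T_\rho(1^R)\to0$ as $\rho\to0$, for every $R>0$. Moreover, $f(x)\le c\liminf_{\rho\to0}N_\rho(f)$ for every function $f=(\lambda u+a)_+$.
\end{lemma}

\begin{proof}
Let $g$ be $f$ or $1^R$. Put $h_\rho=H_{B_\rho}g$ and $v_\rho=h_\rho-g$. By Lemma~\ref{enlem} and the choice of $x$, we have $\E(v_\rho)=O(\rho^n)$. By \eqref{kill}, $\int_{B_\rho}|v_\rho|^pV_P\le\E(v_\rho)$ for each rational ball $P\ni x$ and all small $\rho$. The functions $v_\rho$ are uniformly bounded, and $\sup_PV_P(x)=\infty$. Hence $\rho^{-n}\int_{B_\rho}|v_\rho|^p\to0$. For the same reason, $\rho^{-n}\capa(B_{2\rho},B_{4\rho})\to\infty$.

If $g=1^R$, it follows that $\inf_{B_{\rho/2}}h_\rho\to0$. Then $T_{\rho/2}(1^R)\le T_{\rho/2}(h_\rho)\to0$ by \eqref{tailsup} and \eqref{H}. If $g=f$, then $N_\rho(h_\rho)\le N_\rho(f)+o(1)$. So Lemma~\ref{mv} gives
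\[
f(x)\le\liminf_{\rho\to0}\sup_{B_{\rho/2}}h_\rho\le c\liminf_{\rho\to0}N_\rho(f).\qedhere
\]
\end{proof}

\section{Local boundedness}\label{upper}

The next lemma is the strong maximum principle mentioned in the introduction. Its constants do not depend on the ratios between the radii.

\begin{lemma}\label{round}
There is $\delta\equiv\delta(\data)\in(0,1)$, and for every $\beta>0$ there is $\ell_0\equiv\ell_0(\data,\beta)\in(0,1/4]$, such that the following holds for $0<\ell\le\ell_0$ and $\eps=\delta\ell$. Let $u$ be a solution in $B_{4R_0}$. Let $R_{j+1}\le R_j/8$ for $0\le j\le3$, and let $r\le R_4$. Assume that
\begin{itemize}
\item[(a)] some $0\le F\le u_+$ vanishes in $B_{4R_0}$ and satisfies $T_{4R_0}(F)\le1$ and $T_r(F)\ge\beta$;
\item[(b)] $N_\rho(u_-)\le\eps$ for all $\rho\in[r,R_0]$;
\item[(c)] $f=(2\ell-u)_+$ satisfies $T_{R_{j+1}}(f^{R_j})\le\eps/(4c_1)$ for $j=1,3$.
\end{itemize}
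Then $N_\rho((\ell-u)_+)\le\eps/2$ for all $\rho\in[r,R_4]$.
\end{lemma}

\begin{proof}
Put $A=c_1(3+c_1)$. Let $\lambda$ be given by Lemma~\ref{rules}(2) for $\theta=1/(4c_1A)$. Set $\delta=1/(\lambda A)$ and $\ell_0=\min\{1/4,\ell_1(\beta,\delta)/2\}$.

By (a), (b) and Lemma~\ref{rules}(3), $S_\rho(f)\le(2+c_1)\eps$ for $\rho\in[r,R_1]$. By (c) and Lemma~\ref{rules}(1), $N_\rho(f)\le A\eps$ for $\rho\in[r,R_2]$. Since $\lambda A\eps=\ell$ and $(f-\ell)_+=(\ell-u)_+$, Lemma~\ref{rules}(2) gives
\[
S_\rho((\ell-u)_+)\le\eps/(4c_1)\qquad\text{for }\rho\in[r,R_3].
\]
Another use of (c) and Lemma~\ref{rules}(1) proves the claim.
\end{proof}

We first use it to cross a range of scales on which the tail of the constant function does not decay.

\begin{lemma}\label{stretch}
Let $u$ be a solution in $B_{32R}$, let $x$ be a good point, and let $\beta_0\in(0,1)$. Put
\[
R^+=\tfrac1{16}\sup\{\rho\le R:\ T_\rho(1^R)<\beta_0\}>0.
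\]
Then $T_{R^+}(1^R)<\beta_0$, and $N_\rho(u_+)\le c_2N_{8R}(u_+)$ for all $\rho\in[R^+,R]$, with $c_2\equiv c_2(\data,\beta_0)\ge1$.
\end{lemma}

\begin{proof}
The radius $R^+$ is positive by Lemma~\ref{good}, and the first claim follows from the monotonicity of the tail. Let $f=u_+$, $t>N_{8R}(f)$, $r_*=16R^+$ and $R_j=8^{-j}R/4$. By Lemma~\ref{rules}(2),
\begin{equation}\label{top}
N_\rho(f)\le ct\qquad\text{for }\rho\in[8^{-5}R,R].
\end{equation}

Suppose that $r_*<r\le R_4$, so that $T_r(1^R)\ge\beta_0$. For $a>0$ let $F=(1-f/a)_+\one_{B_R^c}$. Then $T_R(F)\le1$ and $1^R\le F+f^R/a$. By \eqref{top}, there is $\beta\equiv\beta(\data,\beta_0)>0$ such that $T_r(F)\ge\beta$ whenever $a/t$ is large. Take $\ell=\ell_0(\beta)$ and $\eps=\delta\ell$ from Lemma~\ref{round}. Call $a$ \emph{admissible} if
\[
N_\rho((f-a)_+)\le\eps a\qquad\text{for all }\rho\in[r,R_0].
\]
Every $a>\sup f$ is admissible.

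Let $a$ be admissible and $a\ge At$, where $A\equiv A(\data,\beta_0)$ is large. We apply Lemma~\ref{round} to $1-u/a$. Conditions (a) and (b) have just been verified. Condition (c) follows from \eqref{top}, because $(2\ell-1+u/a)_+\le f/a$. We obtain
\[
N_\rho((f-(1-\ell)a)_+)\le\eps a/2\qquad\text{for }\rho\in[r,R_4].
\]
The same bound holds for $\rho\in[R_4,R_0]$ by \eqref{top}. So $(1-\ell)a$ is admissible. Repeating this, we find an admissible $a\le At$. Since $f\le(f-a)_++a$, we get $N_r(f)\le cAt$.

Together with \eqref{top}, this proves the claim for $\rho\in(r_*,R]$. For $\rho\in[R^+,r_*]$, use Lemma~\ref{rules}(2) with outer radius $8r_*$ if $8r_*\le R$, and use \eqref{top} otherwise.
\end{proof}

Next we show that a source cannot persist through many scales that are separated by small tails.

\begin{lemma}\label{inc}
For all $A\ge1$ and $\beta>0$ there are $L\in\mathbb N$ and $\eps_1>0$, depending only on $\data$, $A$ and $\beta$, with the following property. Let $v$ be a solution in $B_R$ with $1\le v\le A$ in $B_R$ and $T_R(v_-)\le A$. Suppose that $R_0\le R/4$ and
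\[
R_{j+1}\le R_j/8,\qquad T_{R_{j+1}}\big((v_+)^{R_j}\big)\le\eps_1\qquad\text{for }0\le j<L.
\]
Then $T_{R_L}(v_-)<\beta$.
\end{lemma}

\begin{proof}
Assume that $T_{R_L}(v_-)\ge\beta$. Let $\ell\le\ell_0(\beta/A)$ be small, and put $\eps=\delta\ell$, $\eps_1=\eps/(4c_1)$ and $a_i=A-i\ell$. Let $I$ be the first index with $a_I\le1/2$, and put $L=4I+1$. We claim that, for $0\le i\le I$,
\[
N_\rho((v-a_i)_+)\le\eps\qquad\text{for }\rho\in[R_L,R_{4i+1}].
\]
For $i=0$ this holds because $(v-A)_+$ vanishes in $B_R$ and is at most $v_+$. To pass from $i<I$ to $i+1$, apply Lemma~\ref{round} to $a_i-v$, with $F=v_-/A$, $r=R_L$ and the radii $R_{4i+1},\dots,R_{4i+5}$. Condition (c) holds since $(2\ell-a_i+v)_+\le v_+$.

Now $1/2\le(v-a_I)_+\le A$ in $B_R$. Lemma~\ref{mv} with $Q=B=B_{R_L}$ and $B'=4B$ gives $A\le c(A)\eps$. This is a contradiction if $\ell$ is small.
\end{proof}

\begin{lemma}\label{dec}
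For every $\eta>0$ there are $L\in\mathbb N$ and $\beta_0\in(0,1)$, depending only on $\data$ and $\eta$, with the following property. Let $F\ge0$ vanish in $B_R$. Suppose that $R_0\le R/16$, and that $R_{j+1}\le R_j/8$ and $T_{R_{j+1}}(1^{R_j})\le\beta_0$ for $0\le j<L$. Then $T_{R_L}(F)\le\eta\,T_R(F)$.
\end{lemma}

\begin{proof}
We may assume $T_R(F)=1$. Let $h=H_{B_{R/2}}F$. Lemmas~\ref{enlem} and \ref{mv} give $h\le c_0$ in $B_{R/4}$, with $c_0\equiv c_0(\data)$. Put $v=2-h/c_0$. Then $1\le v\le2$ in $B_{R/4}$ and $v_+\le2$ in $\R^n$. By \eqref{tailsup}, $T_{R/4}(v_-)\le c$.

Given $\beta>0$, take $L$ and $\eps_1$ from Lemma~\ref{inc}, and let $\beta_0\le\min\{\beta,\eps_1/2\}$. Then $T_{R_L}(v_-)<\beta$. Since $F\le c_0v_-+2c_01^{R_0}$, we get $T_{R_L}(F)\le c\beta$. Choose $\beta=\eta/c$.
\end{proof}

\begin{proposition}\label{sup}
Let $u$ be a solution in $B_{4R}$ and let $x$ be a good point. Then $u_+(x)\le cN_R(u_+)$.
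\end{proposition}

\begin{proof}
We claim that there is $A\equiv A(\data)$ such that, if $N_R(u_+)\le t$, then
\begin{equation}\label{half}
N_\rho((u-At)_+)\le t/2\qquad\text{for some }\rho\le R/8.
\end{equation}
Iterating this, we find radii $\rho_j\to0$ with $N_{\rho_j}((u-2At)_+)\le2^{-j}t$. Lemma~\ref{good} then gives $u(x)\le2At$, which proves the proposition.

To prove \eqref{half}, put $R_0=R/8$ and $F=(u_+)^{R_0/8}$. By Lemma~\ref{rules}(2), $T_{R_0/16}(F)\le c_3t$ with $c_3\equiv c_3(\data)$. Take $L$ and $\beta_0$ from Lemma~\ref{dec} for $\eta=1/(4c_1c_3)$. Define $R_{j+1}=R_j^+$ as in Lemma~\ref{stretch}, and let $\rho=R_{L+2}$.

Since $R_2\le R_0/256$, Lemma~\ref{dec} applies to the radii $R_2,\dots,R_{L+2}$ and gives $T_\rho(F)\le t/(4c_1)$. Since $8R_{j+1}\in[R_{j+1},R_j]$, repeated use of Lemma~\ref{stretch} gives
\[
N_\sigma(u_+)\le c_2^{L+2}t\qquad\text{for }\sigma\in[\rho,R_0].
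\]
By Lemma~\ref{rules}(2) there is therefore $A\equiv A(\data)$ such that $S_\sigma((u-At)_+)\le t/(4c_1)$ for $\sigma\in[\rho,R_0/8]$. Lemma~\ref{rules}(1) now gives \eqref{half}.
\end{proof}

\section{Expansion of positivity}\label{lower}

\begin{proposition}\label{inf}
There are $\delta_0,\ell_*>0$, depending only on $\data$, with the following property. Let $u$ be a solution in $B_{8R}$ with $u\ge0$ in $B_{4R}$, and let $x$ be a good point. Let $h\ge0$ be a $K$-solution in $B_{8R}$ with $\inf_{B_{4R}}h=1$. If $N_R((h-u)_+)\le\delta_0$, then $u(x)\ge\ell_*$.
\end{proposition}

\begin{proof}
By \eqref{H}, $1\le h\le C_H$ in $B_{4R}$. Let $\beta\equiv\beta(\data)>0$ be small, to be fixed at the end. Take $L$ and $\eps_1$ from Lemma~\ref{inc} with $A=2C_H$.

\emph{Step 1: Descent to a smaller scale.} We claim that for every $\delta'>0$ there are $\delta>0$ and $k_*\ge1$, depending only on $\data$, $\eps_1$ and $\delta'$, such that the following holds. If $\sigma\le R$, $v$ is a positive multiple of $u$, and $N_\sigma((h-v)_+)\le\delta$, then
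\begin{equation}\label{descent}
N_{\sigma'}((h-kv)_+)\le\delta'\quad\text{and}\quad T_{\sigma'}(h^\sigma)<\eps_1/2\qquad\text{for some }\sigma'\le\sigma/8,\ 1\le k\le k_*.
\end{equation}

Put $g=(h-v)_+$. Then $(h-kv)_+\le kg$ for $k\ge1$. Since $v_-\le g$ and $v_-$ vanishes in $B_\sigma$, we also have $N_\rho(v_-)\le\delta$ for $\rho\le\sigma$. Lemma~\ref{loc}(3) gives
\begin{equation}\label{short}
N_\rho((h-kv)_+)\le c(k\delta+k^{-\gamma})\qquad\text{for }\sigma/1024\le\rho\le\sigma/8.
\end{equation}
The right-hand side is as small as we wish if we first take $k$ large and then $\delta$ small.

Let $\sigma_*=\sup\{\rho\le\sigma/64:T_\rho(h^\sigma)<\eps_1/2\}$. This is positive by Lemma~\ref{good}, since $h$ is bounded. Put $\sigma'=\sigma_*/8$, so that the second inequality in \eqref{descent} holds. If $\sigma_*\ge\sigma/128$, the first one follows from \eqref{short}.

Otherwise, let $r=2\sigma_*<\sigma/64$, so that $T_r(h^\sigma)\ge\eps_1/2$. By \eqref{tailsup}, $T_\sigma(h)\le c_0$ for some $c_0\equiv c_0(\data)\ge1$. Put $F=c_0^{-1}\min\{h,v_+\}\one_{B_\sigma^c}$. Then $F\le v_+$ and $T_\sigma(F)\le1$. Since $h^\sigma\le c_0F+g^\sigma$, we have $T_r(F)\ge\eps_1/c$ if $\delta$ is small.

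Given $\delta''>0$, Lemma~\ref{rules}(3) provides $\ell\in(0,1)$, depending only on $\data$, $\eps_1$ and $\delta''$, such that
\[
S_\rho((\ell-v)_+)\le\delta''\ell+c_1\delta\qquad\text{for }\rho\in[r,\sigma/64].
\]
Let $k=C_H/\ell$. Then $(h-kv)_+\le k(\ell-v)_+$ in $B_{4R}$. Also $T_{\sigma/128}(g^{\sigma/64})\le c\delta$ by Lemma~\ref{rules}(2). Hence Lemma~\ref{rules}(1) gives
\[
N_r((h-kv)_+)\le c(\delta''+k\delta).
\]
This is as small as we wish if we first take $\delta''$ small and then $\delta$ small. Applying \eqref{short} with $(r,kv)$ in place of $(\sigma,v)$, at the radius $\sigma'=r/16$, proves \eqref{descent}.

\emph{Step 2: Conclusion.} Put $\delta_L=\beta$. Define $\delta_{L-1},\dots,\delta_0$ successively, letting $\delta_j$ be the number $\delta$ given by Step~1 for $\delta'=\delta_{j+1}$. Starting from $R_0=R$, we obtain radii $R_{j+1}\le R_j/8$ and a number $k\le c(\data,\beta)$ such that
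\[
T_{R_{j+1}}(h^{R_j})<\eps_1/2\quad(0\le j<L),\qquad N_{R_L}((h-ku)_+)\le\beta.
\]
Lemma~\ref{inc}, applied to $2h-1$ in $B_{4R}$, gives $T_{R_L}((1-2h)_+)<\beta$. The function $(1-2h)_+$ vanishes in $B_{4R}$, and
\[
(1-2ku)_+\le(1-2h)_++2(h-ku)_+.
\]
Therefore $N_{R_L}((1-2ku)_+)\le c\beta$. Proposition~\ref{sup} gives $1-2ku(x)\le c\beta$, with $c\equiv c(\data)$. Choosing $\beta=1/(2c)$, we conclude that $u(x)\ge1/(4k)$.
\end{proof}

\section{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}\label{final}

\subsection{Harnack inequality}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $B_*=B_{2r}$. In Steps 1 and 2 we assume that $u$ is bounded. Replacing $u$ by $u+T(u_-;B_*)+\eps$ with $\eps>0$, we may also assume that
\begin{equation}\label{norm}
\inf_{B_*}u>0,\qquad T(u_-;B_*)\le\inf_{B_*}u.
\end{equation}
It then suffices to prove $\sup_{B_r}u\le c\inf_{B_r}u$ and to let $\eps\to0$.

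\emph{Step 1: A three-ball inequality.} Let $B$ be a ball with $4B\subset B_*$. Put $M(\lambda)=\sup_{\lambda B}u$ and $m=\inf_Bu$. We claim that, with $\alpha=\gamma^2/(1+\gamma)^2$,
\begin{equation}\label{three}
M(\lambda)\le c_\tau M(\lambda+\tau)^{1-\alpha}m^\alpha\qquad\text{for }1\le\lambda<\lambda+\tau\le2.
\end{equation}
Here $c_\tau$ denotes constants that depend on $\data$ and $\tau$. It is essential that $\alpha$ does not depend on $\tau$.

Normalize $M(\lambda+\tau)=1$, so that $m\le1$. Put
\[
D'=(\lambda+\tau)B,\qquad D=(\lambda+\tfrac\tau2)B,\qquad D''=(\lambda+\tfrac\tau4)B.
\]
By \eqref{norm} and Lemma~\ref{weights}, $U=u+2(m+u_-)$ is a weight in $D'$. Since $u_+\le U$, and $U\le3$ in $D'$, we have $T(u_+;D')\le c$. Let $e$ be the potential of $D$ in $D'$. Lemma~\ref{cacc} gives $\E(u_+e)\le c\capa(D,D')$, and therefore
\[
\iint_{D\times D'}|\nabla u|^p\,d\mu\le c\,\E(u_+e)+c\,\E(e)\le c\capa(D,D').
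\]
Let $h=H_Du_+$ and $v=h-u_+\in\F(D)$. By Lemma~\ref{enlem}, $\E(v)\le c\capa(D,D')$. Put $\theta=\sup_{D''}h$. By \eqref{chain1}, $\theta\le c_\tau\inf_{D''}h$.

The function $\omega=h+\theta+m$ is a weight in $D$, and
\[
u_+\le\max\{2\omega,2|v|\},\qquad h\le\max\{2U,2|v|\}.
\]
Apply Lemma~\ref{gain} in $D$ to $u$ and to $h$. For every $k\ge1$ we obtain $0\le w\in\F(D)$ with $\E(w)\le ck^{-\gamma p}\capa(D,D')$ and
\begin{equation}\label{both}
u_+\le w+2k\omega,\qquad(h-2ku)_+\le w+4k(m+u_-).
\end{equation}
Let $x\in\lambda B$ be a good point. Let $Q$ be the ball centered at $x$ whose radius is $\tau/32$ times that of $B$, so that $8Q\subset D''$. We use Lemma~\ref{loc} with $(D,D')$ in place of $(B,B')$.

By the first inequality in \eqref{both} and Lemma~\ref{weights}(2), Lemma~\ref{loc}(2) applies with $F=2k\omega$. It gives $N(u_+;Q)\le c_\tau(k(\theta+m)+k^{-\gamma})$. So Proposition~\ref{sup} yields
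\begin{equation}\label{up}
M(\lambda)\le c_\tau\big(k(\theta+m)+k^{-\gamma}\big)\qquad\text{for all }k\ge1.
\end{equation}

By the second inequality in \eqref{both}, Lemma~\ref{loc}(3) applies to $2ku$ with $F=4k(m+u_-)$. For $k'\ge1$ it gives
\[
N((h-2kk'u)_+;Q)\le c_\tau k'(km+k^{-\gamma})+c_\tau(k')^{-\gamma}\theta.
\]
Fix $k'\equiv k'(\data,\tau)$ so that the last term is at most $\frac12\delta_0\inf_{D''}h$. There are two possibilities. Either $\theta\le c_\tau(km+k^{-\gamma})$, or $\theta>0$ and the whole right-hand side is at most $\delta_0\inf_{D''}h$. In the second case, divide $h$ and $2kk'u$ by $\inf_{4Q}h$ and apply Proposition~\ref{inf}. This gives $2kk'u(x)\ge\ell_*\inf_{D''}h$ at every good point $x\in B$, and hence $\theta\le c_\tau km$. In both cases,
\[
\theta\le c_\tau(km+k^{-\gamma})\qquad\text{for all }k\ge1.
\]
The choice $k=m^{-1/(1+\gamma)}$ gives $\theta+m\le c_\tau m^{\gamma/(1+\gamma)}$. Inserting this into \eqref{up}, with $k=m^{-\gamma/(1+\gamma)^2}$, proves \eqref{three}.

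\emph{Step 2: Absorption.} Fix $J\in\mathbb N$ with $(1-\alpha)^J\le1/16$. Applying \eqref{three} $J$ times with $\tau=1/J$ gives
\[
M(1)/m\le c\,(M(2)/m)^{1/16}.
\]
Let $\Gamma$ be the supremum of $\sup_Bu/\inf_Bu$ over all balls $B$ with $4B\subset B_*$. It is finite by \eqref{norm}. For such a ball $B$, any two points of $2B$ are joined by a chain of at most eight overlapping balls that are centered in $2B$ and have half the radius of $B$. Their fourfold dilates lie in $B_*$. Hence $M(2)/m\le\Gamma^8$. It follows that $\Gamma\le c\,\Gamma^{1/2}$, that is, $\Gamma\le c$.

Another chain of balls gives $\sup_{\lambda B_*}u\le c(\data,\lambda)\inf_{\lambda B_*}u$ for each $\lambda<1$. Thus \eqref{harnack} holds for bounded solutions, with any fixed ratio between the two radii. In particular, $K'$ satisfies \eqref{H} with a constant depending only on $\data$.

\emph{Step 3: Unbounded solutions.} We may assume $t=T(u_-;B_{2r})<\infty$. Let $D=B_{3r/2}$, and let $H_D'$ be the solution operator for $K'$. Put
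\[
g_k=\max\{-k,\min\{u,k\}\},\qquad u_k=H_D'g_k,\qquad h_k=H_D'\min\{u_-,k\}.
\]
By the comparison principle, $u_k\ge-h_k$. By Step~2, all previous results apply with $K'$ in place of $K$. So Lemmas~\ref{enlem} and \ref{mv}, together with \eqref{chain1} and \eqref{tailsup}, give $h_k\le ct$ in $B_{5r/4}$ and $T(h_k;B_{5r/4})\le ct$. Applying Step~2 to $u_k+ct$ in $B_{5r/4}$, we get
\[
\sup_{B_r}u_k\le c\inf_{B_r}u_k+ct.
\]
By dominated convergence, $\nabla g_k\to\nabla u$ in $L^p(\mu)$ on $(D\times\R^n)\cup(\R^n\times D)$. The nearest point projection onto a closed subspace of a uniformly convex space is continuous, and $u$ is a minimizer in $D$. Hence $u_k-g_k\to0$ in $\F(D)$. A subsequence of $u_k$ therefore converges to $u$ almost everywhere, and \eqref{harnack} follows.
\end{proof}

\subsection{Mixed-order equations}

\begin{proof}[Proof of Corollary~\ref{cor}]
Since $\nu\le a+b\le L$, the kernel \eqref{mixed} is comparable to
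\[
\frac1{|x-y|^{n+sp}}+\frac{b(x,y)}{|x-y|^{n+tp}}\ \text{ for }|x-y|\le1,\qquad\frac{a(x,y)}{|x-y|^{n+sp}}+\frac1{|x-y|^{n+tp}}\ \text{ for }|x-y|>1.
\]
So (1) follows from Theorem~\ref{main}.

For (2), constants may also depend on $s,t,\nu,L$. Let $q=2t/s$ and $r_k=R^{q^k}$, so that $r_{k+1}\le r_k/4$. By \eqref{tailbound},
\[
T(\one_{B_{r_k}^c};B_{2r_{k+1}})^{p-1}\le c\,r_{k+1}^{sp}r_k^{-tp}=c\,r_k^{tp}.
\]
Apply \eqref{harnack} in $B_{2r_{k+1}}$ to $u-\inf_{B_{r_k}}u$ and to $\sup_{B_{r_k}}u-u$, and add the two inequalities. For some $\vartheta\in(0,1)$ we obtain
\[
\osc_{B_{r_{k+1}}}u\le\vartheta\osc_{B_{r_k}}u+c\,r_k^{tp/(p-1)}\|u\|_{L^\infty(\R^n)}.
\]
Hence $\osc_{B_{r_k}}u\le c\,\vartheta_1^k\|u\|_{L^\infty(\R^n)}$ for some $\vartheta_1\in(0,1)$. Since $q^k=\log r_k/\log R$, the claim follows.
\end{proof}

\end{document}
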